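\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}
\newtheorem{warning}[thm]{Warning}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Kred}{\widetilde{\mathrm{K}}}
\newcommand{\Kcont}{\mathrm{K}^{\mathrm{cont}}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\THH}{\mathrm{THH}}
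\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CycSp}{\mathrm{CycSp}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Calk}{Calk}
\DeclareMathOperator*{\colim}{colim}

\title{Purity of $K(n)$-local algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $K(n)$-localized algebraic K-theory of an $\bE_1$-ring depends only on the localization of the ring at $K(n-1)\oplus K(n)$, for every prime and every $n\ge 2$. This answers a question of Land, Mathew, Meier, and Tamme. It follows that the two forms of Waldhausen's chromatic tower have the same Morava K-theories at all positive heights, and that the redshift upper bound for dualizable categories holds with Morava K-theories in place of telescopes. The proof rests on the descent spectral sequence along $\bS\to\MU$. In Morava K-theory it has only two lines from the $\EE_3$-page on, whatever the ring.
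\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Morava K-theories $K(n)_*\K(A)$ of the algebraic K-theory of an arbitrary $\bE_1$-ring~$A$ by descent from complex bordism. The structural theorems about chromatically localized algebraic K-theory are formulated in terms of the telescopes $T(n)$, whereas most calculations in chromatic homotopy theory take place $K(n)$-locally. The two localizations differ for every $n\ge 2$, by work of Burklund--Hahn--Levy--Schlank~\cite{BHLS23}. We show that the $K(n)$-local theory is nevertheless self-contained: the part of $A$ that is invisible to the Morava K-theories contributes nothing to $K(n)_*\K(A)$.

The method comes from the work of Angelini-Knoll--Hahn--Wilson on the syntomic cohomology of Morava K-theory~\cite{AKHW24}. They use the circle-equivariant map $\THH(\MU)\to \MU$ to filter the topological cyclic homology of a noncommutative $\MU$-algebra, and they convert a horizontal vanishing line into a comparison between telescopic and chromatic localization. We find that, once $\MU$-homology is taken, the same map produces a vanishing line for every ring.

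\subsection{Three questions about purity}

The redshift conjectures of Ausoni--Rognes~\cite{AR08} predict that the height $n$ part of $\K(A)$ is governed by the heights $n-1$ and $n$ of $A$. The purity theorem of Land--Mathew--Meier--Tamme~\cite{LMMT24} and Clausen--Mathew--Naumann--Noel~\cite{CMNN24} makes this precise: a $T(n-1)\oplus T(n)$-equivalence of $\bE_1$-rings induces a $T(n)$-equivalence on K-theory. Its counterpart for Morava K-theory is posed as a question in~\cite[\S 1]{LMMT24}.

\begin{quest}[$K(n)$-local purity]\label{quest:purity}
Let $A$ be an $\bE_1$-ring and let $n\ge 2$. Is the map
\[
\K(A)\longrightarrow \K(L_{K(n-1)\oplus K(n)}A)
\]
a $K(n)$-equivalence?
\end{quest}

Equivalently, one asks whether $L_{K(n)}\K$ inverts every $K(n-1)\oplus K(n)$-equivalence $A\to B$. The telescope conjecture would have reduced this to the purity theorem. That reduction is still available when $A$ and $B$ are $\MU$-modules. It is also available when $B=0$, because a $K(i)$-acyclic ring is $T(i)$-acyclic by the nilpotence theorem~\cite{HS98}. The fiber of a general ring map has no unit, and the nilpotence theorem does not apply to it.

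The closest further result known to us is the cyclotomic redshift theorem of Ben-Moshe--Carmeli--Schlank--Yanovski~\cite{BMCSY25}. It implies that $L_{K(n)}\K$ inverts those maps of $T(n-1)$-local rings that become equivalences after passing to the infinite cyclotomic extension. A recent note in~\cite{JS26} identifies cyclotomic completion at height $2$ with $K(2)$-localization. Where that identification applies, it gives the case $n=3$ for $T(2)$-local rings.

We single out two instances of the problem. The first goes back to Waldhausen's program~\cite{Wal84} of approaching $\K(\bS_{(p)})$ through a chromatic tower. There are two candidates for this tower, built from the finite localizations $L_h^f$ and from the localizations $L_h$ at the Lubin--Tate theories.

\begin{quest}[The two chromatic towers]\label{quest:towers}
Can Morava K-theory distinguish $\K(L_h^f\bS)$ from $\K(L_h\bS)$?
\end{quest}

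The second concerns Efimov's continuous K-theory $\Kcont$ of dualizable stable $\infty$-categories~\cite{Efi24}. Purity implies that K-theory raises telescopic height by at most one. Ben-Moshe has recently given another proof of this bound~\cite{Ben26}, and Jin has extended purity and the bound to dualizable categories~\cite{Jin26}.

\begin{quest}[The redshift bound for dualizable categories]\label{quest:bound}
Suppose that all objects of a dualizable category $\cC$ are annihilated by $K(n-1)$ and $K(n)$. Is $\Kcont(\cC)$ annihilated by $K(n)$?
\end{quest}

For compactly generated $\cC$, the nilpotence theorem again allows one to replace Morava K-theories by telescopes. In general it does not. The kernel of $L_n^f\Sp\to L_n\Sp$ is dualizable and is annihilated by every Morava K-theory of finite height, but for $n\ge 2$ it is not annihilated by $T(n)$.

\subsection{Statement of results}

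We answer all three questions, at every prime.

\begin{convention}
A prime $p$ is fixed throughout, and all heights are finite. A \emph{ring} is an $\bE_1$-ring spectrum, with no connectivity assumption. We write $\K$ for nonconnective algebraic K-theory. The functors $L_h^f$ and $L_h$ take values in $p$-local spectra.
\end{convention}

\begin{thmx}[Purity]\label{thm:purity}
Let $n\ge 2$. If a map of rings $A\to B$ is a $K(n-1)\oplus K(n)$-equivalence, then $\K(A)\to \K(B)$ is a $K(n)$-equivalence. In particular, for every ring $A$,
\[
L_{K(n)}\K(A)\simeq L_{K(n)}\K(L_nA)\simeq L_{K(n)}\K(L_{K(n-1)\oplus K(n)}A)\,.
\]
\end{thmx}

\begin{thmx}[Chromatic towers]\label{thm:towers}
For all $h\ge 1$ and $n\ge 1$, the maps
\[
\K(L_h^f\bS)\longrightarrow \K(L_h\bS)
\qquad\text{and}\qquad
\K(\Sp_{T(h)}^{\omega})\longrightarrow \K(\Sp_{K(h)}^{\omega})
\]
are $K(n)$-equivalences.
\end{thmx}

\begin{thmx}[Redshift bound]\label{thm:bound}
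Let $n\ge 2$, and let $\cC$ be a dualizable stable $\infty$-category such that $K(n-1)\otimes x=0$ and $K(n)\otimes x=0$ for all $x\in\cC$. Then $K(n)\otimes \Kcont(\cC)=0$.
\end{thmx}

Our fourth result says that neither the hypothesis nor the conclusion of Theorem~\ref{thm:purity} can be improved in the evident ways. Its first part classifies the purity theorems that $L_{K(n)}\K$ satisfies.

\begin{thmx}[Sharpness]\label{thm:sharp}
Let $n\ge 2$.
\begin{enumerate}
\item Let $E$ be a spectrum. The functor $L_{K(n)}\K$ inverts all $E$-equivalences of rings if and only if $K(n-1)_*E\ne 0$ and $K(n)_*E\ne 0$.
\item There is a map of connective rings that is a $K(m)$-equivalence for every $m\ge 0$, but does not induce a $T(n)$-equivalence on K-theory.
\end{enumerate}
\end{thmx}

The positive statements above all come from the following theorem, applied with $M=\MU$.

\begin{thmx}[Descent]\label{thm:descent}
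Let $n\ge 2$, let $M$ be an $\bE_\infty$-ring with $K(n)_*M\ne 0$, and let $A$ be any ring.
\begin{enumerate}
\item The map
\[
L_{K(n)}\K(A)\longrightarrow \Tot L_{K(n)}\K(A\otimes M^{\otimes\bullet+1})
\]
is an equivalence.
\item The descent spectral sequence
\[
\EE_2^{s,t}=H^s\big(K(n)_t\K(A\otimes M^{\otimes \bullet+1})\big)\Longrightarrow K(n)_{t-s}\K(A)
\]
converges, and its $\EE_3$-page vanishes outside of the lines $s=0$ and $s=1$.
\item If $M=\MU$, there is an integer $r$, depending only on $p$ and $n$, such that the descent spectral sequence for $\pi_*L_{K(n)}\K(A)$ has $\EE_{r+1}^{s,*}=0$ for $s\ge r$.
\end{enumerate}
\end{thmx}

\begin{remark}
For connective $A$, Dundas--Rognes proved that $\K(A)\simeq \Tot \K(A\otimes \MU^{\otimes\bullet+1})$ by a connectivity estimate~\cite{DR18}. Such an estimate gives no control after periodic localization. Indeed, the $T(n)$-local analog of Theorem~\ref{thm:descent}(1) is false for some connective rings; see Remark~\ref{rem:telescopic-descent}.
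\end{remark}

\begin{remark}
Here is what we take from~\cite{AKHW24}, which builds on the even filtration of Hahn--Raksit--Wilson~\cite{HRW22}. A ring with no commutativity of its own can be studied through the map $\THH(\MU)\to\MU$. This map is only circle-equivariant, so one bounds the filtrations on $\TC^-$ and $\TP$ separately, and pays one extra line in passing to $\TC$~\cite[\S 4.4]{AKHW24}. A vanishing line then lets periodic localization pass through a totalization, whose terms can be handled by the telescope conjecture for $\MU$-modules~\cite[\S 4.3]{AKHW24}.

In~\cite{AKHW24} the ring is an $\MU$-algebra, and the vanishing line is the outcome of a computation. Our rings need not be $\MU$-algebras, and we compute nothing. We instead take the $\MU$-homology of $\TC$ and move this copy of $\MU$ inside the homotopy fixed points, in the spirit of the continuous homology of Bruner--Rognes~\cite{BR05}. There it turns $\THH(\MU)\to \MU$ into an equivariant retraction.
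\end{remark}

\begin{remark}
We do not decide whether, for $n\ge 3$, the functor $L_{T(n)}\K$ inverts all $K(n-1)\oplus T(n)$-equivalences. Theorem~\ref{thm:towers} makes no assertion about rational or mod $p$ homology.
\end{remark}

\section{Topological cyclic homology and the descent filtration}\label{sec:tc}

In this section we prove the vanishing line at the level of cyclotomic spectra. Section~\ref{sec:structures} collects the properties of topological cyclic homology that we use. The descent filtration is defined in Section~\ref{sec:filtration}, and Section~\ref{sec:vanishing} shows that any two consecutive maps in it compose to zero in $M$-homology.

\subsection{Structures on topological cyclic homology}\label{sec:structures}

\begin{rec}\label{rec:cyc}
We follow Nikolaus--Scholze~\cite{NS18}. A cyclotomic spectrum is a spectrum $X$ with an $S^1$-action and an equivariant map $\varphi\colon X\to X^{tC_p}$. Cyclotomic spectra form a presentably symmetric monoidal stable $\infty$-category $\CycSp$. The forgetful functor $\CycSp\to \Sp^{BS^1}$ is symmetric monoidal and preserves colimits, and $\THH$ is a symmetric monoidal functor from rings to $\CycSp$~\cite[\S II.1, \S IV.2]{NS18}.

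We write
\[
\TC^-(X)=(X^{hS^1})^\wedge_p\qquad\text{and}\qquad \TP(X)=(X^{tS^1})^{\wedge}_p\,.
\]
Both are exact functors of the underlying object of $\Sp^{BS^1}$. For bounded below $X$, the $p$-completed topological cyclic homology, which we denote simply by $\TC(X)$, sits in a natural fiber sequence
\begin{equation}\label{eq:NS}
\Sigma^{-1}\TP(X)\longrightarrow \TC(X)\longrightarrow \TC^-(X)
\end{equation}
with boundary map $\varphi-\can$~\cite[Corollary 1.5]{NS18}.
\end{rec}

For a spectrum $W$ and a cyclotomic spectrum $X$, we write $W\otimes X$ for the tensoring of $\CycSp$ over spectra. The circle acts trivially on the factor $W$.

\begin{lem}\label{lem:assembly}
If $W$ is a connective spectrum and $X$ is a bounded below cyclotomic spectrum, then the assembly map induces an equivalence
\[
(W\otimes \TC(X))^\wedge_p\simeq \TC(W\otimes X)\,,
\]
natural in $X$.
\end{lem}

\begin{proof}
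After a shift we may assume that $X$ is connective. Clausen--Mathew--Morrow prove that $\TC/p$ preserves all colimits of connective cyclotomic spectra~\cite[Theorem 2.7, Corollary 2.15]{CMM21}. Both sides of
\[
W\otimes \TC(X)/p\longrightarrow \TC(W\otimes X)/p
\]
therefore preserve colimits in the connective spectrum $W$. The map is an equivalence for $W=\bS$, which generates connective spectra under colimits. Since $\TC(W\otimes X)$ is $p$-complete, the lemma follows.
\end{proof}

We will use the following observation twice.

\begin{lem}\label{lem:two-step}
Let $U_i\to Y_i\to Z_i$, for $i=0,1,2$, be fiber sequences of spectra, with maps of fiber sequences from index $2$ to index $1$ and from index $1$ to index $0$. If $Z_2\to Z_1$ and $U_1\to U_0$ are null, then so is $Y_2\to Y_0$.
\end{lem}

\begin{proof}
The composite $Y_2\to Y_1\to Z_1$ factors through $Z_2\to Z_1$, so $Y_2\to Y_1$ lifts to $U_1$. Hence $Y_2\to Y_0$ factors through $U_1\to U_0$.
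\end{proof}

\subsection{The descent filtration}\label{sec:filtration}

For the rest of Section~\ref{sec:tc}, we fix a connective $\bE_\infty$-ring~$M$.

\begin{defin}\label{def:fil-tc}
Let $\iota\colon J\to \bS$ be the fiber, in $\CycSp$, of the unit map $\bS\to \THH(M)$. For a bounded below cyclotomic spectrum $X$ and $s\ge 0$, we set
\[
\fil^s_M\TC(X):=\TC(J^{\otimes s}\otimes X)\,.
\]
The map $\iota$ makes these spectra into a tower over $\fil^0_M\TC(X)=\TC(X)$.
\end{defin}

Since $J$ is $(-1)$-connective, each $J^{\otimes s}\otimes X$ is bounded below.

\begin{lem}\label{lem:tot}
For a connective ring $A$, there is an equivalence of towers
\[
\fil^s_M\TC(\THH(A))\simeq \fib\big(\TC(A)\to \Tot_{s-1}\TC(A\otimes M^{\otimes \bullet+1})\big)\,,
\]
where $\Tot_{-1}=0$.
\end{lem}

\begin{proof}
Let $B$ be an algebra in a symmetric monoidal stable $\infty$-category with exact tensor product, and let $I$ be the fiber of its unit. The tower $\fib(\mathbf{1}\to \Tot_{s-1}B^{\otimes\bullet+1})$ is equivalent to the tower $I^{\otimes s}$ by~\cite[Proposition 2.14]{MNN17}. We take $B=\THH(M)$ in $\CycSp$ and apply the exact functor $\TC(-\otimes\THH(A))$, which commutes with the finite limit $\Tot_{s-1}$. It remains to use that $\THH$ is symmetric monoidal.
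\end{proof}

\subsection{The vanishing line}\label{sec:vanishing}

\begin{lem}\label{lem:null}
The map $M\otimes\iota\colon M\otimes J\to M$ is null in $\Sp^{BS^1}$.
\end{lem}

\begin{proof}
As an $\bE_\infty$-ring with circle action, $\THH(M)$ is the tensor of $M$ with the space $S^1$~\cite[Proposition IV.2.2]{NS18}. Collapsing $S^1$ to a point gives a map $\epsilon\colon \THH(M)\to M$ of $\bE_\infty$-rings with circle action, where the action on the target is trivial. The composite
\[
M=M\otimes \bS\longrightarrow M\otimes \THH(M)\xrightarrow{\ M\otimes\epsilon\ } M\otimes M\longrightarrow M
\]
is the identity in $\Sp^{BS^1}$, because $\epsilon$ is unital. Thus the first map has a retraction, and the map $M\otimes\iota$ from its fiber is null.
\end{proof}

\begin{prop}\label{prop:vanishing-tc}
For every bounded below cyclotomic spectrum $X$ and every $s\ge 0$, the map
\[
\big(M\otimes \fil_M^{s+2}\TC(X)\big)^\wedge_p\longrightarrow \big(M\otimes \fil_M^{s}\TC(X)\big)^\wedge_p
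\]
is null.
\end{prop}

\begin{proof}
Put $X_i=M\otimes J^{\otimes (s+i)}\otimes X$ for $i=0,1,2$. By Lemma~\ref{lem:assembly}, the map in question is the composite
\[
\TC(X_2)\longrightarrow\TC(X_1)\longrightarrow \TC(X_0)\,.
\]
Each map $X_{i+1}\to X_i$ is obtained by tensoring $M\otimes\iota$ with a cyclotomic spectrum, so it is null in $\Sp^{BS^1}$ by Lemma~\ref{lem:null}. It therefore induces null maps on $\TC^-$ and on $\TP$. Now apply Lemma~\ref{lem:two-step} to the fiber sequences~\eqref{eq:NS} for $X_2$, $X_1$, and $X_0$.
\end{proof}

\begin{warning}
The order of the two steps matters. We must move $M$ inside $\TC$ before appealing to~\eqref{eq:NS}, because Lemma~\ref{lem:assembly} has no analog for $\TC^-$ or $\TP$. Note also that the nullhomotopy of Lemma~\ref{lem:null} is not required to be compatible with $\varphi$.
\end{warning}

\section{Descent for algebraic K-theory}\label{sec:descent}

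Our aim here is Theorem~\ref{thm:descent}. We recall the necessary chromatic input in Section~\ref{sec:setup}, transport the vanishing line from $\TC$ to K-theory in Section~\ref{sec:transport}, and deduce the theorem in Section~\ref{sec:ss}.

\subsection{Setup}\label{sec:setup}

We use without comment that $T(i)$-acyclic spectra are $K(i)$-acyclic, and that every $K(i)$-module is a sum of shifts of $K(i)$. For $i\ge 1$, we also use that $p$-completion maps are $T(i)$-equivalences and that bounded above spectra are $T(i)$-acyclic.

\begin{rec}\label{rec:purity}
We need two theorems about telescopically localized K-theory.
\begin{enumerate}
\item For $n\ge 1$, a $T(n-1)\oplus T(n)$-equivalence of rings induces a $T(n)$-equivalence on K-theory~\cite{LMMT24,CMNN24}. Here we take $T(0)=\bS[1/p]$.
\item For $n\ge 2$ and a connective ring $A$, the cyclotomic trace $\K(A)\to\TC(A)$ is a $T(n)$-equivalence. This follows from~\cite{DGM13} and~\cite{Mit90}; see~\cite[\S 4]{LMMT24}.
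\end{enumerate}
\end{rec}

By a \emph{thick ideal} we mean a class of spectra closed under shifts, extensions, retracts, and tensoring with arbitrary spectra.

\begin{rec}\label{rec:chromatic}
We also need three facts from chromatic homotopy theory.
\begin{enumerate}
\item The spectrum $L_n\bS$ lies in the thick ideal generated by $L_n\BP$, by the theorem of Hopkins--Ravenel~\cite[Chapter 8]{Rav92}. Since $L_n\BP$ is a retract of $\MU\otimes L_n\bS$, it follows that $L_n\bS$ lies in the thick ideal generated by $\MU$.
\item If $V$ is a finite $p$-local spectrum of type $n$, then $L_nV=L_{K(n)}V$ lies in the thick ideal generated by $K(n)$~\cite[\S 8]{HS99}.
\item For $i\ge 1$, the spectra $\MU\otimes T(i)$ and $K(i)$ have the same acyclics~\cite[\S 1]{Hov95}. This is the telescope conjecture for complex bordism.
\end{enumerate}
\end{rec}

\subsection{The descent filtration on K-theory}\label{sec:transport}

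From now on, $M$ is an $\bE_\infty$-ring and $A$ is a ring. Neither is assumed connective.

\begin{defin}
For $s\ge 0$, we set
\[
\fil_M^s\K(A):=\fib\big(\K(A)\to \Tot_{s-1}\K(A\otimes M^{\otimes\bullet+1})\big)\,.
\]
\end{defin}

\begin{prop}\label{prop:vanishing-k}
For all $n\ge 2$ and $s\ge 0$, the map
\[
L_{K(n)}\big(M\otimes \fil_M^{s+2}\K(A)\big)\longrightarrow L_{K(n)}\big(M\otimes \fil_M^{s}\K(A)\big)
\]
is null.
\end{prop}

\begin{proof}
Write $A'=\tau_{\ge 0}A$ and $M'=\tau_{\ge 0}M$. Because $n-1\ge 1$, the maps $A'\to A$ and $M'\to M$ are $T(n-1)\oplus T(n)$-equivalences. The same then holds for $A'\otimes (M')^{\otimes k}\to A\otimes M^{\otimes k}$, for each $k\ge 0$. By Recollection~\ref{rec:purity}, both maps of augmented cosimplicial spectra
\[
\K(A\otimes M^{\otimes\bullet+1})\longleftarrow \K(A'\otimes (M')^{\otimes\bullet+1})\longrightarrow \TC(A'\otimes (M')^{\otimes\bullet+1})
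\]
are levelwise $K(n)$-equivalences. Partial totalizations are finite limits, so Lemma~\ref{lem:tot} gives an equivalence of towers
\[
L_{K(n)}\big(M\otimes\fil^s_M\K(A)\big)\simeq L_{K(n)}\big(M'\otimes \fil^s_{M'}\TC(\THH(A'))\big)\,.
\]
The functor $L_{K(n)}$ factors through $p$-completion, so the claim follows from Proposition~\ref{prop:vanishing-tc}.
\end{proof}

\begin{defin}
Fix $n\ge 2$ and $M$. A spectrum $W$ has \emph{exponent at most $r$} if
\[
L_{K(n)}\big(W\otimes \fil_M^{s+r}\K(A)\big)\longrightarrow L_{K(n)}\big(W\otimes \fil_M^{s}\K(A)\big)
\]
is null for every ring $A$ and every $s\ge 0$.
\end{defin}

\begin{cor}\label{cor:exponent}
Let $n\ge 2$, and suppose that $K(n)_*M\ne 0$.
\begin{enumerate}
\item The spectrum $K(n)$ has exponent at most $2$.
\item Every finite $p$-local spectrum of type $n$ has finite exponent.
\item If $M=\MU$, then $\bS$ has finite exponent.
\end{enumerate}
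\end{cor}

\begin{proof}
Having exponent at most $r$ is invariant under $K(n)$-equivalences. It passes to shifts, to retracts, and to tensor products with arbitrary spectra. By Lemma~\ref{lem:two-step}, an extension of spectra of exponents at most $r$ and $r'$ has exponent at most $r+r'$. In particular, the spectra of finite exponent form a thick ideal.

By Proposition~\ref{prop:vanishing-k}, $M$ has exponent at most $2$. Since $K(n)\otimes M$ is a nonzero $K(n)$-module, it has a shift of $K(n)$ as a retract. This proves (1). Statement (2) follows from (1) and Recollection~\ref{rec:chromatic}(2). Statement (3) follows from Recollection~\ref{rec:chromatic}(1).
\end{proof}

\subsection{The descent spectral sequence}\label{sec:ss}

\begin{lem}\label{lem:ss}
Let $\cdots\to Y^2\to Y^1\to Y^0$ be a tower of spectra in which every map $Y^{s+r}\to Y^s$ is zero on homotopy groups. Then its spectral sequence converges to $\pi_*Y^0$ with a finite filtration. Moreover, $\EE_{r+1}=\EE_\infty$, and $\EE_{r+1}^{s,*}=0$ for $s\ge r$.
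\end{lem}

\begin{proof}
Put $Y^s=Y^0$ for $s<0$. Let $j\colon \pi_*Y^s\to \pi_*(Y^s/Y^{s+1})$ be the projection, and let $\partial$ be the boundary map to $\pi_{*-1}Y^{s+1}$. Then $\EE_k^s=Z_k^s/B_k^s$, where
\[
Z_k^s=\partial^{-1}\im\big(\pi_*Y^{s+k}\to \pi_*Y^{s+1}\big)\,,\qquad
B_k^s=j\ker\big(\pi_*Y^s\to \pi_*Y^{s-k+1}\big)\,.
\]
For $k\ge r+1$, the hypothesis gives $Z_k^s=\ker\partial=\im j$ and $B_k^s=j\ker(\pi_*Y^s\to\pi_*Y^0)$. Hence
\[
\EE_k^s\cong \im(\pi_*Y^s\to \pi_*Y^0)\big/\im(\pi_*Y^{s+1}\to\pi_*Y^0)\,,
\]
and these images vanish for $s\ge r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
The fiber of the map in (1) is the $K(n)$-local spectrum
\[
Y=\lim_s L_{K(n)}\fil^s_M\K(A)\,.
\]
Let $V$ be a finite $p$-local spectrum of type $n$. Tensoring with $V$ commutes with limits and with $L_{K(n)}$. By Corollary~\ref{cor:exponent}(2), $V\otimes Y$ is therefore the limit of a tower in which all sufficiently long composites are null, so $V\otimes Y=0$. Since $K(n)_*V\ne 0$, the spectrum $Y$ is $K(n)$-acyclic, and hence zero.

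For (2), apply Lemma~\ref{lem:ss} with $r=2$ to the tower $K(n)\otimes \fil^s_M\K(A)$. Its terms are already $K(n)$-local, so the hypothesis of the lemma is Corollary~\ref{cor:exponent}(1). Its layers are those of the Tot-tower of the cosimplicial spectrum $K(n)\otimes\K(A\otimes M^{\otimes\bullet+1})$, which identifies the $\EE_2$-page.

For (3), apply Lemma~\ref{lem:ss} to the tower $L_{K(n)}\fil^s_{\MU}\K(A)$, with $r$ the exponent of $\bS$ provided by Corollary~\ref{cor:exponent}(3).
\end{proof}

\section{Purity and its consequences}\label{sec:consequences}

We prove Theorem~\ref{thm:purity} in Section~\ref{sec:purity}, and apply it to Waldhausen's towers in Section~\ref{sec:towers} and to dualizable categories in Section~\ref{sec:redshift}. Section~\ref{sec:iterated} records a consequence for iterated K-theory. We end with the proof of Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

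\subsection{Purity}\label{sec:purity}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
Let $I$ be the fiber of $A\to B$. By hypothesis, $K(i)\otimes I=0$ for $i=n-1$ and $i=n$. Recollection~\ref{rec:chromatic}(3) gives $T(i)\otimes \MU\otimes I=0$ for the same $i$. Consequently
\[
A\otimes \MU^{\otimes k}\longrightarrow B\otimes\MU^{\otimes k}
\]
is a $T(n-1)\oplus T(n)$-equivalence for every $k\ge 1$. By Recollection~\ref{rec:purity}(1), the map of cosimplicial spectra
\[
L_{K(n)}\K(A\otimes\MU^{\otimes\bullet+1})\longrightarrow L_{K(n)}\K(B\otimes\MU^{\otimes\bullet+1})
\]
is an equivalence. By Theorem~\ref{thm:descent}(1), its totalization is $L_{K(n)}\K(A)\to L_{K(n)}\K(B)$.

The last assertion follows because both ring maps $A\to L_nA\to L_{K(n-1)\oplus K(n)}A$ are $K(n-1)\oplus K(n)$-equivalences.
\end{proof}

\subsection{Chromatic towers}\label{sec:towers}

\begin{prop}\label{prop:towers}
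For every ring $A$ and all $h,n\ge 1$, the map $\K(L_h^fA)\to \K(L_hA)$ is a $K(n)$-equivalence.
\end{prop}

\begin{proof}
The map $L_h^fA\to L_hA$ is a $K(m)$-equivalence for every $m\ge 0$. Indeed, for $m\le h$ both sides have the $K(m)$-homology of $A$, and for $m>h$ both sides are $K(m)$-acyclic. For $n\ge 2$, we conclude by Theorem~\ref{thm:purity}.

For $n=1$, note that the map is a rational equivalence of $p$-local rings. It is a $T(1)$-equivalence by the height one telescope conjecture~\cite{Mah81,Mil81}. Thus Recollection~\ref{rec:purity}(1) applies directly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:towers}]
For the first map, take $A=\bS$ in Proposition~\ref{prop:towers}. For the second, take $A=\End(V)$, where $V$ is a finite $p$-local spectrum of type $h$. The spectra $L_h^fV$ and $L_hV$ are compact generators of $\Sp_{T(h)}$ and $\Sp_{K(h)}$, with endomorphism rings $L_h^fA$ and $L_hA$. Morita theory thus identifies the functor $\Sp^\omega_{T(h)}\to \Sp^\omega_{K(h)}$ with extension of scalars of perfect modules along $L_h^fA\to L_hA$.
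\end{proof}

\subsection{Redshift}\label{sec:redshift}

\begin{rec}\label{rec:efimov}
We recall the construction of continuous K-theory from~\cite{Efi24}. Let $\cC$ be a dualizable stable $\infty$-category, and let $j\colon \cC^{\omega_1}\to\Ind(\cC^{\omega_1})$ be the Yoneda embedding of its $\omega_1$-compact objects. The colimit functor $\Ind(\cC^{\omega_1})\to \cC$ has a fully faithful left adjoint $\hat\jmath$. The quotient of $\Ind(\cC^{\omega_1})$ by the image of $\hat\jmath$ is compactly generated by the images $qx$ of the objects $jx$. Writing $\Calk(\cC)$ for its compact objects, we have a fiber sequence
\[
\Kcont(\cC)\longrightarrow \K(\cC^{\omega_1})\xrightarrow{\ \K(q)\ } \K(\Calk(\cC))\,.
\]
For $x,y\in\cC^{\omega_1}$, the counit $\hat\jmath y\to jy$ gives a fiber sequence of mapping spectra
\begin{equation}\label{eq:calkin}
\map(jx,\hat\jmath y)\longrightarrow \map(x,y)\longrightarrow \map(qx,qy)\,.
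\end{equation}
\end{rec}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $x\in\cC^{\omega_1}$ and $i\in\{n-1,n\}$. Since $jx$ is compact and $\hat\jmath$ preserves colimits,
\[
K(i)\otimes \map(jx,\hat\jmath x)\simeq \map\big(jx,\hat\jmath(K(i)\otimes x)\big)=0\,.
\]
By~\eqref{eq:calkin}, the ring map $\End(x)\to \End(qx)$ is a $K(n-1)\oplus K(n)$-equivalence.

Write $\langle x\rangle$ for the thick subcategory generated by $x$. The functor $q\colon \langle x\rangle\to\langle qx\rangle$ is extension of scalars of perfect modules along $\End(x)\to\End(qx)$. By Theorem~\ref{thm:purity}, it induces a $K(n)$-equivalence on K-theory. The subcategories $\langle x\rangle$ form a filtered system with union $\cC^{\omega_1}$, and the corresponding subcategories $\langle qx\rangle$ have union $\Calk(\cC)$. Since K-theory preserves filtered colimits, $\K(q)$ is a $K(n)$-equivalence. Its fiber $\Kcont(\cC)$ is therefore $K(n)$-acyclic.
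\end{proof}

\subsection{Iterated K-theory}\label{sec:iterated}

Algebraic K-theory can take a ring that satisfies the telescope conjecture to one that does not~\cite{BHLS23}. Telescopic purity therefore does not allow one to compute iterated K-theory one $K(n)$-local step at a time. Theorem~\ref{thm:purity} does.

\begin{cor}
Let $h\ge 1$, and let $A$ be an $\bE_\infty$-ring with $K(m)_*A=0$ for all $m>h$. Define $\bE_\infty$-rings by
\[
A_0=A\,,\quad A_{i+1}=\K(A_i)\,,\qquad B_0=L_{K(h)}A\,,\quad B_{i+1}=L_{K(h+i+1)}\K(B_i)\,.
\]
Then $L_{K(h+i)}A_i\simeq B_i$ for every $i\ge 0$.
\end{cor}

\begin{proof}
We show by induction that $A_i$ is $K(m)$-acyclic for $m>h+i$, and that the natural map $A_i\to B_i$ is a $K(h+i)$-equivalence. Both statements hold for $i=0$.

Assume them for $i$. Theorem~\ref{thm:purity}, applied to $A_i\to 0$, gives the first statement for $i+1$. The rings $A_i$ and $B_i$ are both $K(h+i+1)$-acyclic, the latter because it is $L_{h+i}$-local. So $A_i\to B_i$ is a $K(h+i)\oplus K(h+i+1)$-equivalence, and Theorem~\ref{thm:purity} gives the second statement for $i+1$.
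\end{proof}

\subsection{Sharpness}\label{sec:sharp}

For a spectrum $X$, let $\bS\oplus X$ be the trivial square-zero extension, and let $\Kred(X)$ be the fiber of $\K(\bS\oplus X)\to\K(\bS)$. The idea of testing purity statements on these rings is borrowed from~\cite{LMMT24}.

\begin{lem}\label{lem:derivative}
Let $W$ be a spectrum and $X$ a connective spectrum with $W\otimes X\ne 0$. Then $W\otimes \Kred(\Sigma^kX)\ne 0$ for some $k\ge 0$.
\end{lem}

\begin{proof}
The identification of stable K-theory with topological Hochschild homology~\cite[Chapter 5]{DGM13} gives
\[
\colim_k \Sigma^{-k}\Kred(\Sigma^kX)\simeq \Sigma\THH(\bS;X)\simeq \Sigma X\,.
\]
Tensoring with $W$ preserves this colimit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We begin with (1). If $K(i)_*E\ne 0$, then a shift of $K(i)$ is a retract of $K(i)\otimes E$, so every $E$-equivalence is a $K(i)$-equivalence. The condition in (1) is therefore sufficient, by Theorem~\ref{thm:purity}.

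Suppose that $K(n-1)_*E=0$. Then the ring map $K(n-1)\to 0$ is an $E$-equivalence. Angelini-Knoll--Hahn--Wilson prove that $L_{T(n)}\K(K(n-1))\ne 0$, and that $L_n^f\K(K(n-1))\simeq L_n\K(K(n-1))$~\cite[Theorems A and C]{AKHW24}. Together these give $L_{K(n)}\K(K(n-1))\ne 0$, so $L_{K(n)}\K$ does not invert this map.

Suppose next that $K(n)_*E=0$, and let $k(n)=\tau_{\ge 0}K(n)$. By Lemma~\ref{lem:derivative}, there is an integer $a\ge 0$ with $K(n)\otimes\Kred(\Sigma^a k(n))\ne 0$. The ring map $\bS\oplus\Sigma^ak(n)\to\bS\oplus\Sigma^aK(n)$ has bounded above fiber, so it is a $T(n-1)\oplus T(n)$-equivalence. Hence $K(n)\otimes \Kred(\Sigma^aK(n))\ne 0$ by Recollection~\ref{rec:purity}(1). Thus $\bS\oplus\Sigma^aK(n)\to\bS$ is an $E$-equivalence that $L_{K(n)}\K$ does not invert.

For (2), we use the failure of the telescope conjecture at height $n$~\cite{BHLS23}. It provides a spectrum $Y$ with $K(n)\otimes Y=0$ and $T(n)\otimes Y\ne 0$. Put
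\[
X=\tau_{\ge 0}(T(n)\otimes Y)\,.
\]
The homotopy groups of $X$ are $p$-power torsion, so $X$ is rationally trivial. For $m\ge 1$ we have $K(m)\otimes X\simeq K(m)\otimes T(n)\otimes Y=0$, because $K(m)\otimes T(n)=0$ when $m\ne n$. On the other hand,
\[
T(n)\otimes X\simeq T(n)\otimes T(n)\otimes Y\ne 0\,,\]
since $T(n)\otimes T(n)$ is again a telescope of a type $n$ complex and so has the same acyclics as $T(n)$. By Lemma~\ref{lem:derivative}, the map $\bS\oplus\Sigma^aX\to\bS$ has the required properties for some $a\ge 0$.
\end{proof}

\begin{remark}\label{rem:telescopic-descent}
Suppose that Theorem~\ref{thm:descent}(1) held for $M=\MU$ and all connective rings with $T(n)$ in place of $K(n)$. The proof of Theorem~\ref{thm:purity} would then show that $L_{T(n)}\K$ inverts the map of Theorem~\ref{thm:sharp}(2). So for each $n\ge 2$, descent along $\bS\to\MU$ holds for $K(n)$-local K-theory and fails for $T(n)$-local K-theory.
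\end{remark}

\end{document}
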